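\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\hP}{\widehat{\mathbf{P}}}
\newcommand{\hE}{\widehat{\mathbf{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\|#2)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Regime-switching bridges under finite entropy]{The Schr\"odinger Bridge for Regime-Switching Jump Diffusions under Finite Entropy Alone}
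\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zlotchevski and Chen determined the dynamics of the Schr\"odinger bridge of a regime-switching jump diffusion, assuming that the bridge has a potential which is a positive classical solution of the backward equation. We determine the dynamics whenever the bridge exists. The coefficients may be merely measurable, the diffusion may degenerate, and no transition density is needed. In this generality a potential need not exist, but its ratios do, and they give the drift, the jump intensity and the switching rates. If the reference martingale problem has a unique solution, the drift correction is a pointwise derivative and the resulting feedback is the unique optimal control.

The construction rests on a result of independent interest. The Fortet--Sinkhorn algorithm converges in KL divergence, on any measurable space and with any finite number of marginal constraints, as soon as the constraints can be met with finite divergence.
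\end{abstract}
\keywords{Schr\"odinger bridge, regime-switching jump diffusion, Doob transform, stochastic control, Sinkhorn algorithm, iterative proportional fitting}
\subjclass{60J25, 60H10, 93E20, 94A17}
\maketitle

\section{Introduction}
This work concerns the Schr\"odinger bridge problem (SBP) whose reference process is a jump diffusion with regime switching. Zlotchevski and Chen \cite{ZC25} proved that the bridge is a process of the same type, and they expressed its coefficients through a potential $\varphi$. Their theorem presupposes that $\varphi$ exists and is positive, smooth and harmonic. These are conditions on an unknown of the problem, and they fail in simple models. Our purpose is to describe the bridge without them.

\subsection{Set-up of the problem}
Let $\cS=\{1,\dots,|\cS|\}$ be the set of regimes, $E=\R^d\times\cS$ and $\Omega=D([0,T];E)$. We write $y=(x,i)$ for a point of $E$, $Y_t=(X_t,\Lambda_t)$ for the canonical process, and $\bP_t$ for the law of $Y_t$ under a path measure $\bP$. The reference dynamics are
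\begin{equation}\label{sde}
\left\{\begin{aligned}
dX_t&=b(t,Y_t)dt+\sigma(t,Y_t)dB_t+\int_{|z|\le1}\gamma(t,Y_{t-},z)\tilde N(dt,dz)\\
&\qquad+\int_{|z|>1}\gamma(t,Y_{t-},z)N(dt,dz)+\int_{\R_+}\beta(t,Y_{t-},w)N_1(dt,dw),\\
d\Lambda_t&=\int_{\R_+}\alpha(t,Y_{t-},w)N_1(dt,dw).
\end{aligned}\right.
\end{equation}
Here $B$ is a $d$-dimensional Brownian motion, and $N$, $N_1$ are Poisson random measures on $\R^\ell$, $\R_+$ with intensities $\nu(dz)dt$, $dw\,dt$. The three are independent, and a tilde denotes compensation. For $j\ne i$, the pair $(\beta,\alpha)(t,y,w)$ equals $(\psi_{ij}(t,x)-x,\,j-i)$ when $w$ lies in an interval $\Delta_{ij}(t,x)$ of length $Q_{ij}(t,x)$. These intervals are disjoint and measurably chosen, and $(\beta,\alpha)=0$ outside them. Thus the process switches from $(x,i)$ to $(\psi_{ij}(t,x),j)$ at rate $Q_{ij}(t,x)$. We put $a=\sigma\sigma^\top$ and keep the two standing assumptions that \cite{ZC25} makes on the reference process.

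\smallskip\noindent\textbf{Assumption (C).} All coefficients are Borel. The functions $b$, $\sigma$, $\psi_{ij}$, $Q_{ij}\ge0$ and $\sup_{z\neq0}|\gamma(\cdot,z)|/(1\wedge|z|)$ are locally bounded, $\gamma(\cdot,0)=0$, and $\nu$ is a L\'evy measure.

\smallskip\noindent\textbf{Assumption (G1).} There is a Borel family $\{\bP^{t,y}\}$ of laws of weak solutions of \eqref{sde} started from $y$ at time $t$, which is strong Markov for the right-continuous canonical filtration. The reference measure is the weak solution $\bR=\int\bP^{0,y}\bR_0(dy)$.

\smallskip
Under $\bP^{t,y}$ the path is taken to equal $y$ before time $t$. Uniqueness of solutions is not part of (G1).

\begin{dfn}
Given probability measures $\rho_0,\rho_T$ on $E$, the \emph{Schr\"odinger bridge} $\hP$ is the minimizer of $\KL{\bP}{\bR}$ over all $\bP$ with $\bP_0=\rho_0$ and $\bP_T=\rho_T$.
\end{dfn}

\subsection{Static Aspect of the SBP}
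Our only requirement on the targets is the one without which there is no bridge.

\smallskip\noindent\textbf{Assumption (F).} Some $\bP$ with $\bP_0=\rho_0$ and $\bP_T=\rho_T$ has $\KL{\bP}{\bR}<\infty$.

\smallskip
Let $\bP^0=\int\bP^{0,y}\rho_0(dy)$. If $\bP_0=\rho_0$, then $\KL{\bP}{\bR}=\KL{\rho_0}{\bR_0}+\KL{\bP}{\bP^0}$. We may therefore replace $\bR$ by $\bP^0$, and we write $V=\KL{\hP}{\bP^0}<\infty$.

For a Borel function $g:E\to[0,\infty)$, set $\varphi^g(t,y)=\bE^{t,y}[g(Y_T)]$. If $0<\varphi^g(0,\cdot)<\infty$ $\rho_0$-a.e., we define the \emph{Doob transform}
\[
\bP^g=\frac{g(Y_T)}{\varphi^g(0,Y_0)}\,\bP^0 .
\]
Conditioning on $Y_0$ shows that a measure $f(Y_0)g(Y_T)\bP^0$ with initial law $\rho_0$ equals $\bP^g$. When $\hP=\bP^g$, we say that $\hP$ has \emph{product form} and call $\varphi=\varphi^g$ its \emph{potential}.

The main theorem of Zlotchevski and Chen \cite[Theorem 2.2.1]{ZC25} uses two more assumptions. Their (G2) asks that $\bR_{0T}\ll\bR_0\otimes\bR_T$ and $\KL{\rho_0\otimes\rho_T}{\bR_{0T}}<\infty$, where $\bR_{0T}$ is the joint law of the endpoints. It gives (F) and the product form. Their (H) asks that $\varphi$ be a positive $C^{1,2}$ solution of the backward equation. The conclusion is that $\hP$ arises from \eqref{sde} by adding $a\nabla\log\varphi$ and a small-jump correction to the drift, and by multiplying the rate of each jump $y\to y'$ by $\varphi(t,y')/\varphi(t,y)$. Their control theorem \cite[Theorem 2.3.3]{ZC25} needs a stronger assumption (H$'$).

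\subsection{Main Results}
Assumptions (C), (G1) and (F) are in force throughout.

\subsection*{The Fortet--Sinkhorn algorithm}
\textbf{Theorem \ref{ipf}} states that the algorithm converges in KL divergence whenever the constraints can be met with finite divergence. It holds on any measurable space and for any finite number of marginals. Its iterates are Doob transforms, and a subsequence of them defines a function $\Phi(t,y;s,y')$. This function takes the place of $\varphi(s,y')/\varphi(t,y)$, whether or not $\varphi$ exists.

\subsection*{Schr\"odinger bridge generator}
\textbf{Theorem \ref{main}} is our main result on the dynamics. With no further assumption, $\hP$ is a strong Markov regime-switching jump diffusion, and its generator is given by the formula of \cite{ZC25}, read in terms of $\Phi$. By \textbf{Corollary \ref{coef}}, the coefficients produced by the algorithm converge to those of $\hP$.

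\subsection*{SDE, stochastic control and differentiability}
The remaining results need a representation property (R). It holds if the reference martingale problem has a unique solution, and it also holds under (G2) and (H). Under (R), \textbf{Theorem \ref{control}} gives the SDE of the bridge and shows that its feedback is the unique optimal control among all predictable controls. \textbf{Theorem \ref{diff}} shows that $\Phi$ is differentiable almost everywhere along the reference process, and that this derivative gives the drift. Thus the SDE, the generator and the constrained control theorem of \cite{ZC25} are special cases of our results.

\subsection*{Examples}
Section \ref{examples} treats a killing model in which (H) fails, a model with no measurable potential, and a model showing that (R) cannot be dropped from Theorems \ref{control} and \ref{diff}.

\subsection{Motivation, Background and Assumptions}
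The closest results on non-smooth potentials are due to L\'eonard. In \cite{L11} he finds the extended generator of a finite-entropy transform of product form, for a stationary reference process, and applies it to continuous diffusions and countable chains. In \cite{L22} he treats continuous diffusions with invertible $a$ by means of an extended gradient. He lists the case of jumps as a remaining problem, the obstacle being martingale representation. Theorem \ref{main} needs neither a representation theorem nor the product form.

Approximating a jump-diffusion bridge by Doob transforms is an idea of \cite{ZC24}, where the product form and a smoothing property of the semigroup are assumed. The product form is known to fail in general \cite{FG}. Baradat and L\'eonard \cite{BL} replace it by an abstract additive functional, and recover it under irreducibility. Girsanov theory under finite entropy \cite{L12} provides predictable coefficients for $\hP$, but does not identify them.

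Csisz\'ar \cite{Cs} proved convergence of iterative proportional fitting on finite spaces. On general spaces, R\"uschendorf \cite{Ru} proved it under boundedness conditions, Nutz and Wiesel \cite{NW} for continuous costs with exponential moments, and Ghosal and Nutz \cite{GN}, with a rate, under moment bounds on the potentials. Feasibility alone was known to give convergence of the marginals; see \cite{Le}. For regime switching, \cite[Theorem 3.3.1]{ZC25} assumes compact supports and a positive continuous density, and Eichinger, Kazeykina, Ren and Wang \cite{EKRW} obtain an exponential rate under stronger conditions of this kind. For several constraints, the recent papers \cite{JBW,SE} assume, respectively, an asymptotic entropy-consistency condition and additional regularity. To our knowledge, convergence of the iterates under feasibility alone is new, even for two marginals. We do not obtain a rate.

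\subsection{Notation and Terminology}
The filtration $\{\cF_t\}$ is the usual $\bP^0$-augmentation of the canonical one. Expectations under $\bP^0$ and $\hP$ are written $\bE^0$ and $\hE$. We put
\[
H(r)=r\log r-r+1\quad(r\ge0).
\]
With $t$ understood, $y^z=(x+\gamma(t,y,z),i)$ and $y^{(j)}=(\psi_{ij}(t,x),j)$ are the states reached from $y=(x,i)$ by a jump and by a switch. The jump kernel $J$ is defined by
\[
\int F(y')J(t,y,dy')=\int_{\{z:\,y^z\ne y\}}F(y^z)\nu(dz)+\sum_{j\ne i}Q_{ij}(t,x)F(y^{(j)}).
\]
We write $M^c$ for the continuous martingale part of a semimartingale $M$, and $[\cdot,\cdot]^c$ for the continuous part of a covariation. Our reference for stochastic calculus is \cite{JS}.

\section{The Fortet--Sinkhorn Algorithm}
\subsection{Convergence under Finite Entropy}
In this subsection, $\bQ_0$ is a probability measure on an arbitrary measurable space. Let $\pi_1,\dots,\pi_m$ be measurable maps from this space to other measurable spaces, which carry probability measures $\rho^1,\dots,\rho^m$. Put
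\[
\Pi=\{\bP:\ \bP\circ\pi_j^{-1}=\rho^j\text{ for all }j\},\qquad V=\inf_{\bP\in\Pi}\KL{\bP}{\bQ_0}.
\]
The algorithm fits the constraints in cyclic order. With $j(n)\in\{1,\dots,m\}$ congruent to $n+1$ modulo $m$, it sets
\[
\bQ_{n+1}=a_n(\pi_{j(n)})\,\bQ_n,\qquad a_n=\frac{d\rho^{j(n)}}{d(\bQ_n\circ\pi_{j(n)}^{-1})},\qquad \delta_n=\int\log a_n\,d\rho^{j(n)}.
\]
Note that $\delta_n=\KL{\bQ_{n+1}}{\bQ_n}$.

\begin{thm}\label{ipf}
Suppose that $V<\infty$. Then the algorithm is well defined, the infimum $V$ is attained at a unique $\hP\in\Pi$, and
\[
\sum_{k\ge0}\delta_k=V,\qquad \KL{\hP}{\bQ_n}=\sum_{k\ge n}\delta_k\searrow0 .
\]
\end{thm}

\begin{proof}
We begin with an identity of Csisz\'ar \cite{Cs}. Let $\bP\in\Pi$ have $\KL{\bP}{\bQ_n}<\infty$. Passing to the images under $\pi_{j(n)}$ shows that $a_n$ exists and that $\delta_n\le\KL{\bP}{\bQ_n}$. Hence $\log a_n\in L^1(\rho^{j(n)})$, $\bP\ll\bQ_{n+1}$, and $\KL{\bP}{\bQ_{n+1}}=\KL{\bP}{\bQ_n}-\delta_n$. By induction,
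\begin{equation}\label{pyth}
\KL{\bP}{\bQ_n}=\KL{\bP}{\bQ_0}-\sum_{k<n}\delta_k
\end{equation}
for each $\bP\in\Pi$ with $\KL{\bP}{\bQ_0}<\infty$. In particular, $\bar\delta:=\sum_k\delta_k\le V$.

The task is to find an element of $\Pi$ with divergence at most $\bar\delta$. We build it from the \emph{minimum} of $m$ consecutive iterates. For $D_n=d\bQ_n/d\bQ_0$ and $n\ge1$, define
\[
K_n=\min(D_n,\dots,D_{n+m-1}),\qquad \eta_n=\delta_n+\dots+\delta_{n+m-1}.
\]

\emph{Step 1: the marginals of $K_n\bQ_0$.} Since $H(r)\ge(\sqrt r-1)^2$, we have $\|\sqrt{D_{k+1}}-\sqrt{D_k}\|^2\le\delta_k$ in $L^2(\bQ_0)$. For $n\le l<n+m$, we have pointwise
\[
0\le\sqrt{D_l}-\sqrt{K_n}\le\sum_{k=n}^{n+m-2}\big|\sqrt{D_{k+1}}-\sqrt{D_k}\big|,
\]
and so $\|\sqrt{D_l}-\sqrt{K_n}\|^2\le m\eta_n$. Given $j$, choose $l$ in this range with $\bQ_l\circ\pi_j^{-1}=\rho^j$. The image of $K_n\bQ_0$ under $\pi_j$ is then $(1-e_{n,j})\rho^j$, where
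\[
e_{n,j}(\pi_j)=\bE_{\bQ_l}\big[1-K_n/D_l\,\big|\,\pi_j\big]\in[0,1].
\]
By Jensen's inequality and $K_n\le D_l$,
\begin{equation}\label{defect}
\|e_{n,j}\|^2_{L^2(\rho^j)}\le\int_{\{D_l>0\}}\frac{(D_l-K_n)^2}{D_l}\,d\bQ_0\le4\big\|\sqrt{D_l}-\sqrt{K_n}\big\|^2\le4m\eta_n .
\end{equation}

\emph{Step 2: the negative part of $\log a_k$.} Put $v=-\log a_k$ and $\rho=\rho^{j(k)}$. The definition of $a_k$ gives $\int e^v d\rho\le1$. Therefore
\begin{equation}\label{negpart}
\delta_k\ge\int(e^v-1-v)\,d\rho\ge\frac12\int(v^+)^2d\rho=\frac12\big\|(\log a_k)^-\big\|^2_{L^2(\rho)}.
\end{equation}

\emph{Step 3: the entropy of $K_n$.} We have $K_n\le D_n$ and $\log D_n=\sum_{k<n}\log a_k(\pi_{j(k)})$. Each term of this sum is integrable under $K_n\bQ_0$, by Step 1. Because $e_{n,j}\ge0$, only the negative parts of these terms contribute to the error below:
\begin{align*}
\int K_n\log K_n\,d\bQ_0&\le\sum_{k<n}\int(1-e_{n,j(k)})\log a_k\,d\rho^{j(k)}\\
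&\le\bar\delta+\sum_{k<n}\int e_{n,j(k)}(\log a_k)^-\,d\rho^{j(k)}\\
&\le\bar\delta+2\sqrt{m\eta_n}\sum_{k<n}\sqrt{2\delta_k}\ \le\ \bar\delta+\sqrt{8m\bar\delta\,n\eta_n}.
\end{align*}
The last line uses \eqref{defect}, \eqref{negpart} and the Cauchy--Schwarz inequality.

\emph{Step 4: passage to the limit.} As $\sum_n\eta_n\le m\bar\delta<\infty$, we have $n\eta_n\to0$ along a subsequence. By Step 3, the functions $K_n$ are uniformly integrable along it. A further subsequence thus converges weakly in $L^1(\bQ_0)$ to some $K\ge0$, and $\hP:=K\bQ_0$ belongs to $\Pi$ by \eqref{defect}. The functional $K\mapsto\int K\log K\,d\bQ_0$ is convex and, by Fatou's lemma, lower semicontinuous on the nonnegative cone of $L^1(\bQ_0)$. It is therefore weakly lower semicontinuous, and
\[
V\le\KL{\hP}{\bQ_0}\le\bar\delta\le V.
\]
By \eqref{pyth}, every minimizer $\bP$ satisfies $\KL{\bP}{\bQ_n}=\sum_{k\ge n}\delta_k\to0$. By Pinsker's inequality it is the total variation limit of $\bQ_n$, so it is unique.
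\end{proof}

\subsection{The Potential Ratio}
We return to the SBP and apply Theorem \ref{ipf} with $\bQ_0=\bP^0$, $\pi_1=Y_T$ and $\pi_2=Y_0$. The iterate $\bP^{(n)}:=\bQ_{2n}$ has initial law $\rho_0$ and a density of the form $f(Y_0)g(Y_T)$. Hence
\begin{equation}\label{sink}
\bP^{(n)}=\bP^{g_n},\qquad g_0=1,\quad g_{n+1}=g_n\frac{d\rho_T}{d\bP^{(n)}_T},\qquad \KL{\hP}{\bP^{(n)}}\searrow0 .
\end{equation}

\begin{dfn}\label{ratio}
A \emph{defining sequence} for $\hP$ is a sequence of Doob transforms $\bP^{h_k}$ with $\sum_k\|\bP^{h_k}-\hP\|_{TV}<\infty$. Writing $\varphi_k=\varphi^{h_k}$, the \emph{potential ratio} is
\[
\Phi(t,y;s,y')=\lim_{k\to\infty}\frac{\varphi_k(s,y')}{\varphi_k(t,y)}
\]
when $0<\varphi_k(t,y)<\infty$ for all large $k$ and the limit exists and is finite. Elsewhere we set $\Phi=1$. Finally, $r(t,y,y')=\Phi(t,y;t,y')$.
\end{dfn}

By \eqref{sink} and Pinsker's inequality, a subsequence of the iterates is a defining sequence. If $\hP$ has product form, we may instead use a constant sequence, and then $\Phi$ is just $\varphi(s,y')/\varphi(t,y)$ wherever this ratio is defined. From now on a defining sequence is fixed. The functions $\Phi$ and $r$ are Borel, and $r(t,y,y)=1$.

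\section{The Schr\"odinger Bridge}
\subsection{Preliminaries of the Schr\"odinger Bridge}
Under $\bP^0$, the process $Y$ is a semimartingale with $d\langle X^c\rangle_t=a(t,Y_t)dt$. Its jump measure $\mu=\sum_{t:\,Y_t\ne Y_{t-}}\delta_{(t,Y_t)}$ has compensator $\mu^p=J(t,Y_{t-},dy')dt$. Let $Z_t=\bE^0[d\hP/d\bP^0\,|\,\cF_t]$ be the c\`adl\`ag density process. Recall that $Z$ stays at $0$ once $Z$ or $Z_-$ vanishes, and that $\inf_tZ_t>0$ $\hP$-a.s.

The first lemma recovers $Z$ from $\Phi$, although $\Phi$ has no continuity at all.

\begin{lem}\label{density}
The following hold $\bP^0$-a.s.
\begin{enumerate}
\item $Z_0=1$, and $\Phi(t,Y_t;s,Y_s)=Z_s/Z_t$ for all $s,t$ with $Z_t>0$.
\item $Z_t=Z_{t-}\,r(t,Y_{t-},Y_t)$ at every jump time $t$ of $Y$.
\end{enumerate}
Moreover, for each stopping time $\tau\le T$, the conditional law of $Y_{\cdot\vee\tau}$ under $\hP$ given $\cF_\tau$ is $\Phi(\tau,Y_\tau;T,\cdot)\,\bP^{\tau,Y_\tau}$, where the dot stands for the terminal state.
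\end{lem}

\begin{proof}
Let $Z^k$ be the c\`adl\`ag density process of $\bP^{h_k}$. By (G1), $Z^k$ agrees a.s.\ at each stopping time with the optional process $\varphi_k(t,Y_t)/\varphi_k(0,Y_0)$. By the optional section theorem, the two processes are indistinguishable. Doob's maximal inequality gives, for $\varepsilon>0$,
\[
\sum_k\bP^0\Big(\sup_t|Z^k_t-Z_t|>\varepsilon\Big)\le\varepsilon^{-1}\sum_k\bE^0|Z^k_T-Z_T|<\infty .
\]
So $Z^k\to Z$ uniformly on $[0,T]$ a.s., and (1) follows.

For (2), consider the predictable set
\[
A_k=\{(\omega,t):\ t>0,\ Z^k_{t-}\,\varphi_k(0,Y_0)\ne\varphi_k(t,Y_{t-})\}.
\]
For a.e.\ $\omega$, its section contains only discontinuity times of $Z^k$ or $Y$, so it is countable. Thus $\mu^p$ does not charge $A_k$, and hence a.s.\ no jump time of $Y$ lies in $A_k$. At a jump time with $Z_{t-}>0$, we get for large $k$
\[
\frac{\varphi_k(t,Y_t)}{\varphi_k(t,Y_{t-})}=\frac{Z^k_t}{Z^k_{t-}}\longrightarrow\frac{Z_t}{Z_{t-}}.
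\]
If $Z_{t-}=0$, both sides of (2) vanish.

Finally, let $F$ be a bounded measurable function of $Y_{\cdot\vee\tau}$. On $\{Z_\tau>0\}$, Bayes' formula and (1) give $\hE[F|\cF_\tau]=\bE^0[F\,\Phi(\tau,Y_\tau;T,Y_T)|\cF_\tau]$. Now apply (G1).
\end{proof}

Next we show that the continuous part of $Z$ acts through a feedback. Statements of this type are classical for additive functionals of Markov processes \cite{CJPS}. Here a direct argument is available.

\begin{lem}\label{feedback}
There is a Borel map $p:[0,T]\times E\to\R^d$, with $p(t,y)$ in the range of $a(t,y)$, such that
\begin{equation}\label{kw}
Z^c=\int_0^\cdot Z_{t-}\,p(t,Y_{t-})\cdot dX^c_t+Z^\perp,
\end{equation}
where $Z^\perp$ is a continuous $\bP^0$-local martingale orthogonal to $X^c$.
\end{lem}

\begin{proof}
The Kunita--Watanabe decomposition \cite[III.4.11]{JS} gives $Z^c=\int G\cdot dX^c+Z^\perp$ with $G$ predictable. We may project $G_t$ on the range of $a(t,Y_{t-})$. As $\langle Z^c\rangle$ does not grow on $\{Z_-=0\}$, we can write $G=Z_-\lambda$ with $\lambda$ predictable and in the same range. Then, $\hP$-a.s.,
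\begin{equation}\label{bracket}
[\log Z,X]^c_s=\int_0^sa(t,Y_t)\lambda_t\,dt .
\end{equation}

Let $\mathcal G_t$ be the $\hP$-completion of $\sigma(Y_s:s\ge t)$. By Lemma \ref{density}(1), the process $(\log Z_s-\log Z_t,X_s)_{s\ge t}$ is $\mathcal G_t$-measurable. Covariations are limits in probability of sums of products of increments, so the increments of \eqref{bracket} after time $t$ are $\mathcal G_t$-measurable too. Taking right derivatives, we find that $a(t,Y_t)\lambda_t$, and hence $\lambda_t$, is $\mathcal G_t$-measurable for a.e.\ $t$.

The bounded variable $\bar\lambda_t=\lambda_t/(1+|\lambda_t|)$ is thus measurable for both $\mathcal G_t$ and $\cF_t$. By the Markov property of $\hP$ (Lemma \ref{density}),
\[
\bar\lambda_t=\hE[\bar\lambda_t|\cF_t]=\hE[\bar\lambda_t|Y_t]\quad\text{for a.e.\ }t.
\]
Let $v(t,Y_t)$, with $v$ Borel, be the conditional expectation of $\bar\lambda$ given $(t,Y_t)$ under $dt\otimes\hP$. Testing against a countable algebra generating the Borel sets of $E$ shows that $v(t,Y_t)=\hE[\bar\lambda_t|Y_t]$ for a.e.\ $t$. Let $p$ be the projection of $\one_{\{|v|<1\}}v/(1-|v|)$ on the range of $a$. Then $\lambda_t=p(t,Y_t)$ holds $dt\otimes\hP$-a.e., that is, $dt\otimes\bP^0$-a.e.\ on $\{Z_t>0\}$. This proves \eqref{kw}.
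\end{proof}

The last preparation is a form of the classical entropy formula (compare \cite{L12}) which allows the density to vanish.

\begin{lem}\label{entropy}
Let $M\ge0$ be a c\`adl\`ag martingale with $M_0=1$ on any filtered probability space. Then, in $[0,\infty]$,
\[
\bE[M_T\log M_T]=\bE\bigg[\frac12\int_0^T\frac{d\langle M^c\rangle_t}{M_{t-}}+\sum_{t\le T}M_{t-}H\Big(\frac{M_t}{M_{t-}}\Big)\bigg],
\]
where the integral and the sum run over $\{M_{t-}>0\}$.
\end{lem}

\begin{proof}
Let $A$ be the increasing process whose terminal value appears on the right. Put $\tau_k=T\wedge\inf\{t:M_t\notin(1/k,k)\}$. Note that $H(v')-H(v)-(v'-v)\log v=vH(v'/v)$ for $v>0$ and $v'\ge0$. It\^o's formula on $[0,\tau_k)$, together with this identity for the jump at $\tau_k$, gives
\[
H(M_{\tau_k})=\int_0^{\tau_k}\log M_{t-}\,dM_t+A_{\tau_k}.
\]
The integrand is bounded, and $\sup_{t\le\tau_k}M_t\le k+M_{\tau_k}$ is integrable. By Davis' inequality the stochastic integral has mean zero. Since $M$ is absorbed at $0$, we have $M_{\tau_k}\to M_T$ and $A_{\tau_k}\nearrow A_T$ a.s. Jensen's inequality and Fatou's lemma give $\bE H(M_{\tau_k})\to\bE H(M_T)=\bE[M_T\log M_T]$, and the claim follows.
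\end{proof}

\subsection{Schr\"odinger Bridge Generator}
For $f$ of class $C^{1,2}$, bounded with bounded derivatives, define at $(t,y)=(t,x,i)$
\begin{equation}\label{gen}
\begin{aligned}
\widehat b&=b+ap+\int_{|z|\le1}\big(r(t,y,y^z)-1\big)\gamma(t,y,z)\,\nu(dz),\\
\widehat Lf&=\widehat b\cdot\nabla f+\frac12\operatorname{tr}(a\nabla^2f)+\sum_{j\ne i}r(t,y,y^{(j)})\,Q_{ij}(t,x)\big(f(t,y^{(j)})-f(t,y)\big)\\
&\quad+\int_{\R^\ell}\Big(f(t,y^z)-f(t,y)-\one_{|z|\le1}\gamma(t,y,z)\cdot\nabla f(t,y)\Big)r(t,y,y^z)\,\nu(dz).
\end{aligned}
\end{equation}
The reference generator $L$ corresponds to $p=0$ and $r=1$. The \emph{energy} of $(p,r)$ is
\[
\cE=\hE\int_0^T\Big(\frac12|\sigma^\top p|^2(t,Y_t)+\int H\big(r(t,Y_t,y')\big)J(t,Y_t,dy')\Big)dt .
\]

\begin{thm}\label{main}
Suppose that Assumptions \textup{(C)}, \textup{(G1)} and \textup{(F)} hold.
\begin{enumerate}
\item The bridge $\hP$ is strong Markov, with the conditional laws given in Lemma \ref{density}.
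\item The field $p$ is determined, $dt\,\hP_t(dy)$-a.e., by
\[
\big[\log\Phi(0,Y_0;\cdot,Y_\cdot),\,X\big]^c_s=\int_0^s(ap)(t,Y_t)\,dt\qquad\hP\text{-a.s.}
\]
\item We have $\cE\le V$, and all the integrals in \eqref{gen} converge absolutely under $dt$ along $\hP$-a.e.\ path.
\item Under $\hP$, the jump measure has compensator $r(t,Y_{t-},y')J(t,Y_{t-},dy')dt$. For every $f$ as above,
\[
f(s,Y_s)-f(0,Y_0)-\int_0^s\Big(\frac{\partial}{\partial t}+\widehat L\Big)f(t,Y_t)\,dt
\]
is a $\hP$-local martingale.
\end{enumerate}
If $\hP$ has product form, in particular under \textup{(G2)}, all of this holds with $\Phi=\varphi(s,y')/\varphi(t,y)$. No positivity or regularity of $\varphi$ is required.
\end{thm}

\begin{proof}
Part (1) is in Lemma \ref{density}, and (2) is \eqref{bracket}.

For (3), apply Lemma \ref{entropy} to $Z$. By \eqref{kw}, $d\langle Z^c\rangle=Z_-^2|\sigma^\top p|^2dt+d\langle Z^\perp\rangle$. By Lemma \ref{density}(2), the jump times of $Y$ contribute
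\[
\bE^0\int Z_-H(r)\,d\mu=\bE^0\int Z_-H(r)\,d\mu^p=\hE\int H(r)\,d\mu^p .
\]
We obtain
\begin{equation}\label{gap}
V=\cE+\bE^0\bigg[\frac12\int_0^T\frac{d\langle Z^\perp\rangle_t}{Z_{t-}}+\sum_{t:\,Y_t=Y_{t-}}Z_{t-}H\Big(\frac{Z_t}{Z_{t-}}\Big)\bigg]\ge\cE .
\end{equation}
Young's inequality reads $v|r-1|\le H(r)+e^v-1-v$ for $v\ge0$. Use it with $v=1\wedge|z|$ for the jumps and $v=1$ for the switches. Since $\cE<\infty$, we get $\hP$-a.s., with $y=Y_t$,
\[
\int_0^T\Big(|\sigma^\top p|^2+\int(1\wedge|z|)\,|r(t,y,y^z)-1|\,\nu(dz)+\sum_{j\neq i} Q_{ij}\,r(t,y,y^{(j)})\Big)dt<\infty .
\]
Paths are bounded, so (C) gives the rest of (3).

For (4), let $W\ge0$ be a predictable function. By Lemma \ref{density}(2),
\[
\hE\int W d\mu=\bE^0\int ZW d\mu=\bE^0\int Z_-rW d\mu^p=\hE\int rW d\mu^p,
\]
which identifies the compensator. Next, $M^f=f(\cdot,Y)-f(0,Y_0)-\int_0^\cdot(\partial_t+L)f\,dt$ is a $\bP^0$-local martingale with bounded jumps. By Girsanov's theorem \cite[III.3.11, III.3.14]{JS}, $[M^f,Z]$ has a compensator $\langle M^f,Z\rangle$, and $M^f-\int Z_-^{-1}d\langle M^f,Z\rangle$ is a $\hP$-local martingale. Lemmas \ref{density}(2) and \ref{feedback} give
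\[
d[M^f,Z]_t=Z_{t-}\Big(ap\cdot\nabla f\,dt+\int\big(f(t,y')-f(t,Y_{t-})\big)(r-1)\,\mu(dt,dy')\Big).
\]
The compensator is obtained on replacing $\mu$ by $\mu^p$. So the martingale problem holds for the operator
\[
Lf+ap\cdot\nabla f+\int\big(f(t,y')-f(t,y)\big)\big(r(t,y,y')-1\big)J(t,y,dy').
\]
By (3), we may rearrange this into $\widehat Lf$.

For the last assertion, take a constant defining sequence. Almost surely, $\varphi(t,Y_t)=Z_t\varphi(0,Y_0)$ is finite for all $t$, and under $\hP$ it is positive. By compensation, $\varphi(t,y')<\infty$ for $\mu^p$-a.e.\ $(t,y')$. Thus the default value in Definition \ref{ratio} is used only on negligible sets.
\end{proof}

Lemmas \ref{density} and \ref{feedback} and the formula for the compensator use only the existence of a defining sequence. They therefore apply to each iterate $\bP^{(n)}$. This gives a field $p_n$ and the ratios $r_n(t,y,y')=\varphi^{g_n}(t,y')/\varphi^{g_n}(t,y)$.

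\begin{cor}\label{coef}
Along the whole sequence of iterates, and with $0\,H(0/0)=0$,
\[
\hE\int_0^T\Big(\frac12|\sigma^\top(p-p_n)|^2+\int r_nH(r/r_n)\,J(t,Y_t,dy')\Big)dt\le\KL{\hP}{\bP^{(n)}}\searrow0 .
\]
\end{cor}

\begin{proof}
Let $Z^{(n)}$ be the density process of $\bP^{(n)}$. Then $M=Z/Z^{(n)}$ is the density process of $\hP$ with respect to $\bP^{(n)}$. It\^o's formula gives $d[M,X]^c=M_-a(p-p_n)dt$, so the Kunita--Watanabe inequality yields $d\langle M^c\rangle\ge M_-^2|\sigma^\top(p-p_n)|^2dt$. At jump times of $Y$ we have $M=M_-r/r_n$, and under $\bP^{(n)}$ the compensator of $\mu$ is $r_n\mu^p$. The set $\{r_n=0<r\}$ is $\hP$-a.s.\ not charged by $\mu^p$, because $\hP\ll\bP^{(n)}$. Now apply Lemma \ref{entropy} under $\bP^{(n)}$, as in \eqref{gap}, and use \eqref{sink}.
\end{proof}

\subsection{Schr\"odinger Bridge SDE and Stochastic Control}
We now consider the case in which the feedback $(p,r)$ accounts for all of the entropy.

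\smallskip\noindent\textbf{Assumption (R).} $Z^\perp=0$, and $Z$ jumps only when $Y$ jumps.

\smallskip
By \eqref{gap}, (R) is equivalent to $\cE=V$.

\begin{prop}\label{suff}
Assumption \textup{(R)} holds in each of the following cases.
\begin{enumerate}
\item $\bP^0$ is the only solution of the local martingale problem for $L$ with initial law $\rho_0$. In this case \textup{(R)} holds for every $\rho_T$ satisfying \textup{(F)}.
\item $\hP$ has product form and $\varphi$ is $C^{1,2}$ on $(0,T)\times E$, as under \textup{(G2)} and \textup{(H)}. In this case $ap=a\nabla\log\varphi$ holds $dt\,\hP_t(dy)$-a.e.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), $\bP^0$ is the only law with initial distribution $\rho_0$ under which $Y$ has the given semimartingale characteristics. By \cite[III.4.29]{JS}, every local martingale is then the sum of its initial value, an integral against $X^c$, and an integral against $\mu-\mu^p$. Since $\mu^p$ has no atoms in time, the last integral jumps only when $Y$ does. This gives (R).

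In case (2), $Z_t=\varphi(t,Y_t)/\varphi(0,Y_0)$, so on $(0,T)$ the process $Z$ jumps only when $Y$ does. It\^o's formula gives $dZ^c=\nabla\varphi\cdot dX^c/\varphi(0,Y_0)$ on $(0,T)$. Hence $Z^\perp=0$ and $ap=a\nabla\log\varphi$. Finally, $Y_T=Y_{T-}$ a.s., so $Z_T$ is $\cF_{T-}$-measurable and $Z_T=Z_{T-}$.
\end{proof}

Fix any weak solution $(Y,B,N,N_1)$ of \eqref{sde} in which $Y$ has law $\bP^0$, on a space $(\tilde\Omega,\{\tilde\cF_t\},\PP)$ satisfying the usual conditions.

\begin{dfn}
A \emph{control} is a triple of predictable functions $u_t\in\R^d$, $\theta_t(z)\le1$, $\xi_t(w)\ge0$, together with a $\PP$-martingale $M\ge0$ such that
\begin{equation}\label{lin}
M_s=1-\int_0^sM_{t-}u\cdot dB-\int_0^s\!\!\int M_{t-}\theta\,d\tilde N+\int_0^s\!\!\int M_{t-}(\xi-1)\,d\tilde N_1 .
\end{equation}
It is \emph{admissible} if $Y_T$ has law $\rho_T$ under $\QQ=M_T\PP$. Its \emph{cost} is
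\[
\bE_{\QQ}\int_0^T\Big(\frac12|u_t|^2+\int H(1-\theta_t(z))\,\nu(dz)+\int H(\xi_t(w))\,dw\Big)dt .
\]
\end{dfn}

By Girsanov's theorem \cite[III.3.24]{JS}, under $\QQ$ the process $B+\int u\,dt$ is a Brownian motion, and $N$, $N_1$ have compensators $(1-\theta)\nu(dz)dt$, $\xi\,dw\,dt$. The cost is the one in \cite{ZC25}, and the class of controls is larger: they may depend on the past, and they may forbid jumps.

\begin{thm}\label{control}
Every admissible control costs at least $V$. Suppose that \textup{(R)} holds, and define, with $y=(x,i)=Y_{t-}$,
\[
u^*_t=-\sigma^\top p(t,y),\quad\theta^*_t(z)=1-r(t,y,y^z),\quad\xi^*_t(w)=r\big(t,y,(x+\beta(t,y,w),i+\alpha(t,y,w))\big).
\]
With $M=Z(Y)$, this is an admissible control of cost $V$. Any admissible control of cost $V$ has the same $M$ and agrees with it a.e.\ on $\{M_->0\}$.

Under $\QQ^*=Z_T(Y)\PP$, the process $Y$ has law $\hP$. It solves \eqref{sde} with $b$ replaced by $\widehat b$, with $B$ replaced by the Brownian motion $B+\int u^*dt$, and with $N$, $N_1$ having compensators $(1-\theta^*)\nu(dz)dt$, $\xi^*dw\,dt$.
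\end{thm}

\begin{proof}
The measures $N$ and $N_1$ have no common jump times. So $M=M_-(1-\theta)$ at the atoms of $N$, $M=M_-\xi$ at those of $N_1$, and $M$ is continuous elsewhere. By Lemma \ref{entropy} and compensation, the cost of any control equals $\KL{\QQ}{\PP}$. For an admissible control,
\begin{equation}\label{dpi}
\KL{\QQ}{\PP}\ge\KL{\QQ\circ Y^{-1}}{\bP^0}\ge V .
\end{equation}

Assume (R). By Lemma \ref{density}(2), the purely discontinuous part of $Z$ has jumps $Z_-(r-1)$ at the jump times of $Y$, and no other jumps. This is the defining property of an integral against $\mu-\mu^p$ \cite[II.1.27]{JS}. Hence
\[
Z=1+\int Z_-p\cdot dX^c+\int Z_-(r-1)\,d(\mu-\mu^p).
\]
The process $Y$ has the same characteristics in its own filtration and in $\{\tilde\cF_t\}$, so these integrals can be computed in either one. On $\tilde\Omega$ we have $dX^c=\sigma\,dB$, and $\mu$ is the image of those atoms of $N$ and $N_1$ which move $Y$. At the other atoms, $r(t,y,y)=1$. Thus $Z(Y)$ solves \eqref{lin} with $(u^*,\theta^*,\xi^*)$. It is a nonnegative local martingale whose terminal value has mean one, hence a martingale.

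Under $\QQ^*$, the law of $Y$ is $\hP$, and the cost is $\bE^0[Z_T\log Z_T]=V$. Rewriting \eqref{sde} in terms of the new Brownian motion and compensators produces the drift $b-\sigma u^*-\int_{|z|\le1}\theta^*\gamma\,d\nu=\widehat b$.

Conversely, suppose that equality holds throughout \eqref{dpi}. By strict convexity of $H$, $M_T$ is a function of $Y$. By uniqueness of the bridge, $M_T=Z_T(Y)$. Then $M=Z(Y)$, and the integrands in \eqref{lin} agree a.e.
\end{proof}

\subsection{Differentiability of the Potential Ratio}
Theorem \ref{main} describes $p$ through a covariation. Under (R), it is a derivative in a pointwise sense that involves only $\Phi$ and the transition function of the reference process.

\begin{thm}\label{diff}
Suppose that \textup{(R)} holds. For a.e.\ $t$ and $\hP_t$-a.e.\ $y=(x,i)$, the vector $p(t,y)$ is the only element of the range of $a(t,y)$ such that
\begin{equation}\label{expand}
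\frac{\Phi(t,y;t+h,Y_{t+h})-1-p(t,y)\cdot(X_{t+h}-x)}{\sqrt h}\longrightarrow0
\end{equation}
in $\bP^{t,y}$-probability as $h\searrow0$.
\end{thm}

\begin{proof}
We work on $\tilde\Omega$ and regard $(N,N_1)$ as one Poisson measure $N'$ with intensity $n\otimes dt$. By (C) and \eqref{lin}, both $Z$ and the coordinates of $X$ have the form
\[
dU_t=c_t\,dt+G_t\cdot dB_t+\int W_t\,d\tilde N',\qquad\int_0^T\Big(|c|+|G|^2+\int(W^2\wedge|W|)\,dn\Big)dt<\infty\ \text{ a.s.}
\]
For $Z$ we have $G=Z_-\sigma^\top p$, and for the coordinates of $X$ the vectors $G$ are the rows of $\sigma$. We first prove a conditional version of the familiar local expansion of stochastic integrals (compare \cite{Is}). For a.e.\ $t$ and every $\varepsilon>0$, as $h=2^{-k}\to0$,
\begin{equation}\label{local}
\PP\Big(\sup_{s\le h}\big|U_{t+s}-U_t-G_t\cdot(B_{t+s}-B_t)\big|>\varepsilon\sqrt h\ \Big|\ \tilde\cF_t\Big)\to0\quad\text{a.s.}
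\end{equation}

For rational $\kappa\in(0,1)$, split $W$ at $|W|=\kappa$, and put $q_\kappa(t)=\int W_t^2\one_{|W_t|\le\kappa}\,dn$. The process in $s$ inside the absolute value is the sum of three terms: an increment of an absolutely continuous process, finitely many jumps occurring in $(t,t+s]$, and a local martingale $m^\kappa$ with
\[
\langle m^\kappa\rangle_s=\int_t^{t+s}\big(|G_v-G_t|^2+q_\kappa(v)\big)dv .
\]
By Lebesgue's differentiation theorem and Fubini's theorem, for a.e.\ $t$ the following hold a.s.\ for all $\kappa$. The first term is $O(s)$, the second vanishes for small $s$, and $\langle m^\kappa\rangle_s/s\to q_\kappa(t)$. Moreover, $q_\kappa(t)\to0$ as $\kappa\searrow0$. Lenglart's inequality \cite[I.3.30]{JS}, applied conditionally on $\tilde\cF_t$, gives for $\delta>0$
\[
\PP\Big(\sup_{s\le h}|m^\kappa_s|>\tfrac\varepsilon2\sqrt h\ \Big|\ \tilde\cF_t\Big)\le\frac{4\delta}{\varepsilon^2}+\PP\big(\langle m^\kappa\rangle_h\ge\delta h\ \big|\ \tilde\cF_t\big).
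\]
By conditional dominated convergence, the upper limit in \eqref{local} is at most $4\delta/\varepsilon^2+\one_{\{q_\kappa(t)\ge\delta\}}$. Letting $\kappa\searrow0$ and then $\delta\searrow0$ proves \eqref{local}.

Now combine \eqref{local} for $Z$ and for $X$. The Brownian terms cancel. Conditioning on the past of $Y$, we get a.s.\ on $\{Z_t>0\}$, for all rational $\varepsilon>0$,
\[
\bP^0\Big(\sup_{s\le2^{-k}}\Big|\frac{Z_{t+s}}{Z_t}-1-p(t,Y_t)\cdot(X_{t+s}-X_t)\Big|>\varepsilon2^{-k/2}\ \Big|\ Y_{[0,t]}\Big)\to0 .
\]
Take a regular version of this conditional distribution. For a.e.\ past, the future has law $\bP^{t,Y_t}$ under it, and the identity of Lemma \ref{density}(1) holds a.s. Each small $h$ lies in some interval $(2^{-k-1},2^{-k}]$, so \eqref{expand} follows.

Lastly, $B_{t+h}-B_t$ is independent of $\tilde\cF_t$. Hence \eqref{local} for $X$ shows that, for a.e.\ $t$ and $\hP_t$-a.e.\ $y$, the law of $(X_{t+h}-x)/\sqrt h$ under $\bP^{t,y}$ tends to the centered Gaussian law with covariance $a(t,y)$. (By right-continuity, it suffices to check this for rational $h$.) If $p'$ also satisfies \eqref{expand}, then $(p-p')\cdot a(p-p')=0$. This gives uniqueness in the range of $a$.
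\end{proof}

\noindent\textbf{Remark.} Suppose that $\hP$ has product form. At a.e.\ point where
\[
\varphi(t+h,x',i)=\varphi(t,x,i)+\nabla\varphi(t,x,i)\cdot(x'-x)+o(|x'-x|+\sqrt h),
\]
the vector $\nabla\log\varphi$ satisfies \eqref{expand}. So $ap=a\nabla\log\varphi$ there, even if $\varphi$ is not smooth on any open set.

\section{Examples}\label{examples}
\subsection{The Unbalanced SBP}
Take the killing model of \cite[Section 4]{ZC25}. There are two regimes, the process is frozen in regime $2$, and $\psi_{12}(t,x)=x$, $Q_{21}=0$, $\rho_0=\bR_0=\delta_{(x_0,1)}$. We allow any coefficients satisfying (C) and (G1), including a killing rate $Q_{12}$ that depends on $x$. Then (F) says exactly that $\KL{\rho_T}{\bR_T}<\infty$, and $\hP=\bP^g$ with $g=d\rho_T/d\bR_T$.

Since nothing moves in regime $2$, we have $\varphi(t,x,2)=g(x,2)$ for all $t$. Thus (H) fails whenever $g(\cdot,2)$ has no positive $C^2$ version, however smooth the coefficients are. Theorem \ref{main} still applies. For every $\rho_T$ with $\KL{\rho_T}{\bR_T}<\infty$, the killing rate of the bridge is
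\[
Q_{12}(t,x)\,\frac{g(x,2)}{\varphi(t,x,1)} .
\]

\subsection{A Bridge without a Potential}
Irrational rotations are a known source of counterexamples in optimal transport \cite{AP}. We use one to show that $\Phi$ cannot be replaced by a ratio of Borel functions.

Take one regime, $d=2$, $\ell=1$, $b=\sigma=0$, $\nu=\delta_2$ and $\gamma(t,x,z)=(1\wedge|z|)(\Theta x-x)$, where $\Theta$ is a rotation by an irrational multiple of $\pi$. Then $X_t=\Theta^{N_t}X_0$ for a Poisson process $N_t$ of rate $1$. Let $\rho_0=\bR_0$ be uniform on the unit circle. For a bounded Borel function $F$ on the circle, put $S_kF=\sum_{j<k}F\circ\Theta^j$ and
\[
c_F(t,x)=\bE\exp\big(S_{N_T-N_t}F(x)\big),\qquad\bP[F]=\frac{\exp(S_{N_T}F(X_0))}{c_F(0,X_0)}\,\bR .
\]
Let $A=1$ on the upper half of the circle and $A=-1$ on the lower half. Let $\rho_T$ be the terminal law of $\bP[A]$.

\begin{prop}
In this model, \textup{(F)} and \textup{(R)} hold and $\hP=\bP[A]$. Its jump rate is $e^{A(x)}c_A(t,\Theta x)/c_A(t,x)$. For no $t$ is this rate $\rho_0$-a.e.\ equal to $\varphi(\Theta x)/\varphi(x)$ with $\varphi$ Borel, positive and finite.
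\end{prop}

\begin{proof}
Since $|S_{N_T}A|\le N_T$, the divergence $\KL{\bP[A]}{\bR}$ is finite. Set $A_k=A-S_kA/k$. Then $|A_k|\le2$, and $A_k\to A$ a.e.\ by the ergodic theorem. Moreover, $A_k=G_k\circ\Theta-G_k$ with $G_k=-k^{-1}\sum_{j<k}S_jA$. Hence $\log(d\bP[A_k]/d\bR)$ is the sum of a bounded function of $X_0$ and a bounded function of $X_T$. For any $\bP$ with marginals $\rho_0,\rho_T$,
\[
\KL{\bP}{\bR}\ge\bE_{\bP}\log\frac{d\bP[A_k]}{d\bR}=\bE_{\bP[A]}\log\frac{d\bP[A_k]}{d\bR}\longrightarrow\KL{\bP[A]}{\bR},
\]
by dominated convergence. So $\hP=\bP[A]$. Its density process is $Z_t=e^{S_{N_t}A(X_0)}c_A(t,X_t)/c_A(0,X_0)$, which gives (R) and the rate.

If $\varphi$ existed, then $A=G\circ\Theta-G$ a.e.\ with $G=\log(\varphi/c_A(t,\cdot))$. The function $e^{\sqrt{-1}\pi G}$ would be an eigenfunction of $\Theta$ with eigenvalue $-1$. Expanding in a Fourier series shows that an irrational rotation has no such eigenfunction.
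\end{proof}

\subsection{The Role of Uniqueness}
Our last example uses a process of the kind with which Criens and Urusov \cite{CU} showed that a strong Markov semimartingale can lack martingale representation. Let $C\subset\R$ be compact and nowhere dense, with positive Lebesgue measure. Let $q$ be smooth and increasing, with $\{q'=0\}=C$ and $q'=1$ outside a bounded set. For a Brownian motion $W$, the process $X=q(W)$ is strong Markov. It solves \eqref{sde} without jumps, with the bounded continuous coefficients $b=\frac12q''\circ q^{-1}$ and $\sigma=q'\circ q^{-1}$.

Take $W_0=0$, and let $\rho_T$ be the law of $q(W_T+T)$. Then $Z_t=e^{W_t-t/2}$ and $V=T/2$. Theorem \ref{main} applies and gives $\sigma p(t,X_t)=\one_{\{W_t\notin C\}}$. Thus $\cE<V$, and (R) fails.

Both conclusions drawn from (R) fail as well. The control $u^*$ costs less than $V$, so it is not admissible. At the points of $q(C)$, the increment of $X$ is $O(h)$ in probability while $\Phi-1$ is of order $\sqrt h$, so no vector satisfies \eqref{expand}.

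\subsection{Further Questions}
Theorem \ref{ipf} gives no rate, and we do not know which conditions weaker than those of \cite{GN} yield one. We have also left aside the forward potential and the classical forward equation studied in \cite[Section 3]{ZC25}. It would be natural to look for a forward analogue of $\Phi$ by time reversal.

\end{document}
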